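\documentclass[a4paper,11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,enumitem,cite}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\txtd}{\textnormal{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hmu}{\hat{\mu}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
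\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Global stability for noisy Kuramoto oscillators on sparse networks up to the critical coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study identical noisy Kuramoto oscillators on weighted networks of polynomial volume growth, without a mean-field approximation. We prove that the optimal rate $\alpha$ of entropy decay satisfies $\exp(-C\chi^C)\le\alpha\le 2/\chi$, where $\chi$ is the largest eigenvalue of the equilibrium correlation matrix and $C$ does not depend on the number of nodes. Thus a family of such networks is globally stable at a uniform rate if and only if $\chi$ stays bounded. On $\Z^d$ this gives a volume-uniform log-Sobolev inequality for the XY model at every subcritical coupling, which for $d=2$ means up to the Berezinskii--Kosterlitz--Thouless point. We deduce exponential ergodicity from every initial state and exponential mixing under arbitrary boundary conditions. The main step removes the frustration that general boundary conditions create in the cluster representation of the model.
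\end{abstract}

\section{Introduction}

We consider the \emph{noisy Kuramoto system} on a finite graph $(V,E)$ with $N$ nodes,
\begin{equation}\label{eq:sde}
\txtd\theta_x=-\kappa\sum_{y\in V}A_{xy}\sin(\theta_x-\theta_y)\,\txtd t+\sqrt2\,\txtd B_x,\qquad x\in V.
\end{equation}
The phases $\theta_x$ lie in $\R/2\pi\Z$, the $B_x$ are independent Brownian motions, and $\kappa>0$ is the coupling strength. The weights $A_{xy}=A_{yx}\in[0,1]$ vanish unless $xy\in E$. With $J_{xy}:=\kappa A_{xy}$, the invariant measure is the \emph{XY model}
\begin{equation}\label{eq:gibbs}
\mu(\txtd\theta)\propto\exp\Big(\sum_{xy\in E}J_{xy}\cos(\theta_x-\theta_y)\Big)\txtd\theta .
\end{equation}
We ask for which couplings every initial law converges to $\mu$ at a rate that does not deteriorate as $N\to\infty$.

Kuehn and W\"ohrer \cite{KW} address the mean-field version of this question, for general potentials, through McKean--Vlasov equations on graph limits ranging from dense to sparse. For the Kuramoto interaction their entropy method gives exponential convergence to the splay state if $\kappa\,n(A)<\frac12$, where $n(A)$ is the numerical radius. They point out that their condition is not sharp. For sufficiently dense graphs, sharp results for a class of particle systems can be obtained from the mean-field free energy \cite{BBD}. For bounded degrees, however, neighbors remain correlated and the limit of \eqref{eq:sde} is not a McKean--Vlasov equation \cite{LRW}. To find the true threshold one has to work with \eqref{eq:sde} itself.

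Entropy decay for \eqref{eq:sde} is equivalent to a log-Sobolev inequality for $\mu$. Uniform inequalities are known under strong mixing assumptions \cite{SZ}, under the spectral condition of Bauerschmidt and Bodineau \cite{BB}, and when the row sums of $J$ are below $2(4^{1/3}-1)$ \cite{AKV}. Leake and Li \cite{LL} recently obtained a uniform spectral gap for the Glauber dynamics for row sums below $2$, the mean-field value. On $\Z^2$ their condition reads $\kappa<\frac12$, while the critical coupling is at least $\log(1+\sqrt2)\approx0.88$ \cite{ASb}.

For the Ising model, Bauerschmidt and Dagallier \cite{BD} reach the critical point by means of the Ding--Song--Sun inequality \cite{DSS}, by which no external field increases the covariance of two spins. This fails for the components of rotators. Under the weight $\exp(J[\cos(\theta_1-\theta_2)+\cos\theta_1-\cos\theta_2])$ the covariance of $\sin\theta_1$ and $\sin\theta_2$ tends to $\frac34$ as $J\to\infty$, whereas without the fields it is at most $\frac12$.

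The equilibrium theory of the subcritical XY model is more complete. There is a unique translation-invariant Gibbs measure \cite{BFL,MMP}. D'Alimonte and Lammers \cite{DL} prove that the free energy is analytic, using a monotone cluster representation that goes back to Chayes \cite{Chayes}; see also \cite{DF}. Monotonicity compares boundary conditions whose phases lie in one quadrant. An arbitrary state of \eqref{eq:sde} imposes additional sign constraints, which destroy this comparison. Our main task is to remove them.

\medskip
\noindent\textbf{General assumption:} For some integer $\gamma\ge1$, the balls of the graph distance satisfy
\begin{equation}\label{eq:growth}
|B(x,k)|\le v(k):=(1+k)^\gamma,\qquad x\in V,\ k\ge0.
\end{equation}
In particular, all degrees are at most $\Delta:=2^\gamma$. No symmetry of the graph or of the weights is assumed. The constants $C,c>0$ may change from line to line and depend only on $\gamma$ and $\kappa$.

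\subsection{Main results of the paper}
Let $\Gamma(x,y):=\mu(\cos(\theta_x-\theta_y))$, and define the \emph{susceptibility} $\chi\ge1$ as the largest eigenvalue of $\Gamma$. Theorem~\ref{thm:main} states that the optimal rate $\alpha$ of entropy decay satisfies
\[
\exp(-C\chi^C)\le\alpha\le 2/\chi .
\]
Bounded susceptibility is therefore necessary and sufficient for global stability at a rate independent of $N$. Corollary~\ref{cor:local} shows that local observables then forget every initial state, and every boundary condition, exponentially fast. On boxes and tori of $\Z^d$, the log-Sobolev inequality is uniform in the volume exactly when $\kappa$ is below the critical coupling (Proposition~\ref{prop:lattice}). To our knowledge this is new for every $d\ge2$.

\subsection{Structure of the paper}
Section~\ref{sec:tools} collects entropy and correlation inequalities and recalls the cluster representation. In Section~\ref{sec:sparse} we treat the sign constraints, construct a local random map that erases its input, prove the main theorem and discuss its limitations. Section~\ref{sec:examples} contains examples.

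\section{Entropy and correlations}\label{sec:tools}

\subsection{Global stability via log-Sobolev inequalities}
For smooth $f>0$ let $\Ent_\mu f:=\mu(f\log f)-\mu(f)\log\mu(f)$ and $\cI_x(f):=\mu(|\partial_{\theta_x}f|^2/f)$.

\begin{definition}
The \emph{log-Sobolev constant} $\alpha$ is the largest number such that $\alpha\Ent_\mu f\le\sum_x\cI_x(f)$ for all smooth $f>0$.
\end{definition}

If $\rho_t=f_t\mu$ is the law of the solution of \eqref{eq:sde}, the relative entropy $H(\rho_t|\mu)=\Ent_\mu f_t$ has derivative $-\sum_x\cI_x(f_t)$. Hence $\alpha$ is the best rate in $H(\rho_t|\mu)\le e^{-\alpha t}H(\rho_0|\mu)$.

We use the following standard facts \cite{BGL}. The uniform measure on the circle has constant $2$. The constant of a product measure is the minimum over its factors. Adding a function of oscillation $a$ to the energy changes the constant by at most a factor $e^a$ (Holley--Stroock). The entropy of a function of independent variables is at most the sum of its expected entropies in the single variables. Finally, for any probability measure $\nu$,
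\begin{equation}\label{eq:var}
\Ent_\nu f=\min_{a>0}\nu(\Psi(f,a)),\qquad \Psi(f,a):=f\log(f/a)-f+a\ge0,
\end{equation}
and the minimum is attained at $a=\nu(f)$.

For $\Lambda\subset V$, let $\mu_\Lambda$ denote $\mu$ conditioned on the phases outside $\Lambda$.

\begin{lemma}\label{lem:localLSI}
For all $\eta\in(0,1]$ and $\Lambda\subset V$,
\[
\mu(\Ent_{\mu_\Lambda}f)\le\exp\big(C\eta^{-2\gamma}+\eta|\Lambda|\big)\sum_{x\in\Lambda}\cI_x(f).
\]
\end{lemma}
\begin{proof}
Put $\eta':=\eta/(2\Delta(1+\kappa))$. We remove pieces from $\Lambda$ until nothing is left. Given the remaining set $\Lambda'$, pick $x\in\Lambda'$ and the least $k$ with $|\Lambda'\cap B(x,k+1)|\le(1+\eta')|\Lambda'\cap B(x,k)|$, and remove $\Lambda'\cap B(x,k)$. Since $(1+\eta')^k\le v(k)$, we have $k\le C\eta^{-2}$, so each piece has at most $C\eta^{-2\gamma}$ vertices. At most $\Delta\eta'|\Lambda|$ edges join different pieces, and their energy has oscillation at most $\eta|\Lambda|$. Without these edges, $\mu_\Lambda$ is a product over the pieces, and the energy of each factor has oscillation at most $C\eta^{-2\gamma}$. The claim follows from the facts above.
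\end{proof}

\subsection{Decay of correlations}
Two classical inequalities hold on any finite graph with nonnegative couplings. By Ginibre's inequality \cite{Ginibre}, $\Gamma(x,y)$ is nonnegative and nondecreasing in each coupling. The Lieb--Rivasseau inequality \cite{Lieb,Riv} states that for $x\in\Lambda$ and $y\notin\Lambda$,
\begin{equation}\label{eq:LR}
\Gamma(x,y)\le\sum_{z\in\partial\Lambda}\Gamma_\Lambda(x,z)\Gamma(z,y).
\end{equation}
Here $\partial\Lambda$ is the set of vertices of $\Lambda$ with a neighbor outside $\Lambda$, and $\Gamma_\Lambda$ is the correlation matrix of the network induced on $\Lambda$.

\begin{lemma}\label{lem:decay}
If $n\ge0$ is an integer and $\dist(x,y)>n\lceil2\chi\rceil$, then $\Gamma(x,y)\le2^{-n}\chi$.
\end{lemma}
\begin{proof}
Let $k_0:=\lceil2\chi\rceil$ and $\Xi(x,z):=k_0^{-1}\Gamma(x,z)1_{\{1\le\dist(x,z)\le k_0\}}$. As the entries of $\Gamma$ are nonnegative, $\|\Xi\|_{2\to2}\le\frac12$. Averaging \eqref{eq:LR} over $\Lambda=B(x,k)$, $1\le k\le k_0$, gives $\Gamma(x,y)\le(\Xi\Gamma)(x,y)$ whenever $\dist(x,y)>k_0$. Iteration yields $\Gamma(x,y)\le(\Xi^n\Gamma)(x,y)\le2^{-n}\chi$.
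\end{proof}

From now on we fix the scales
\begin{equation}\label{eq:scales}
w:=\lceil C_0\chi^2\rceil,\qquad r:=w^{\gamma+2},\qquad\delta:=e^{-\sqrt w},
\end{equation}
with $C_0=C_0(\gamma,\kappa)$ sufficiently large. We will use, finitely many times, that this makes a given power of $w$ smaller than a given negative power of $\delta$. By Lemma~\ref{lem:decay},
\begin{equation}\label{eq:small}
v(w)\Gamma(x,y)\le v(w)\sqrt w\,2^{-\sqrt{C_0w}/4}\le\delta^5\qquad\text{if }\dist(x,y)\ge w-2.
\end{equation}

\subsection{The cluster representation}
Following \cite{Chayes}, write
\[
(\cos\theta_x,\sin\theta_x)=(s^1_xa^1_x,\,s^2_xa^2_x),\qquad a_x^1=\sin u_x,\quad a_x^2=\cos u_x,
\]
with $u_x\in[0,\frac\pi2]$ and $s_x^j\in\{\pm1\}$. We call $j\in\{1,2\}$ the \emph{color}. For $e=xy$ put $J_e^j:=J_ea_x^ja_y^j$, and introduce bonds $\omega_e^j\in\{0,1\}$, called closed and open. Let $\cX$ be the set of configurations $X=(u,s,\omega)$ in which $\omega^j_{xy}=1$ implies $s_x^j=s_y^j$. Let $\hmu$ be the probability measure on $\cX$ whose density, with respect to Lebesgue and counting measure, is proportional to
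\[
\prod_{j=1,2}\prod_{e\in E}q_e^j,\qquad q_e^j:=e^{-J_e^j}\big(e^{2J_e^j}-1\big)^{\omega_e^j}.
\]
Summing over $\omega$ recovers $\mu$. An \emph{open path} consists of open bonds of a single color, and vertices are \emph{joined} if an open path connects them. Given $(u,\omega)$, the clusters of each color carry independent fair signs.

We collect $(u,\omega)$ in a field $Y$ indexed by $I:=V\cup E$, with $Y_x=u_x$ and $Y_e=(\omega_e^1,\omega_e^2)$, and denote its law by $\varphi$. We order configurations of $Y$ so that $u$, $\omega^1$ and $-\omega^2$ are increasing.

\begin{definition}
A \emph{domain} is a set $D\subset I$ that contains all edges at each of its vertices. We write $V(D)$ for the set of its vertices together with the endpoints of its edges. For $\Lambda\subset V$, the domain $[\Lambda]$ consists of $\Lambda$ and all edges touching $\Lambda$.

A \emph{boundary condition} $b$ for $D$ consists of values of $u$ on $V\setminus D$ and two partitions $\cP^1,\cP^2$ of $V\setminus D$. The law $\varphi_D^b$ of $Y_D$ has density proportional to $\prod_j2^{k_j}\prod_{e\in D}q_e^j$. Here $k_j$ is the number of components of $(V,\{e\in D:\omega^j_e=1\})$ after each class of $\cP^j$ is contracted to a point, or \emph{wired}.
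\end{definition}

A boundary condition increases if $u$ increases, $\cP^1$ becomes coarser and $\cP^2$ becomes finer. The largest and smallest ones are denoted by $+$ and $-$. The definition gives a Markov property: if $D'\subset D$ are domains, then conditioning $\varphi_D^b$ on $Y_{D\setminus D'}=y$ gives $\varphi_{D'}^{b'}$, where $b'$ is an increasing function of $(b,y)$. We always use this version of the conditional law, which is defined for every $y$.

The next two lemmas adapt arguments of \cite{Chayes} and \cite[Section~13]{DL} to our setting.

\begin{lemma}\label{lem:mono}
The law $\varphi_D^b$ is stochastically increasing in $b$. For each vertex $x\in D$, the density of $u_x$ under $\varphi_D^b$ is bounded by $C$ and is $C$-Lipschitz.
\end{lemma}
\begin{proof}
The density of $u$ is proportional to $\mathcal Z_1\mathcal Z_2$, where $\mathcal Z_j$ is the Ising partition function with couplings $(J_e^j)_{e\in D}$ and wiring $\cP^j$. In terms of the corresponding Ising expectations,
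\[
\partial_{u_x}\log(\mathcal Z_1\mathcal Z_2)=\cos u_x\sum_zJ_{xz}a_z^1\langle s_xs_z\rangle_1-\sin u_x\sum_zJ_{xz}a_z^2\langle s_xs_z\rangle_2 .
\]
This is bounded in absolute value by $2\kappa\Delta$, which gives the second claim. By Griffiths' inequalities it is nondecreasing in $b$ and in each $u_y$, $y\ne x$. Integrating one coordinate at a time, we see that the densities $p,p'$ belonging to $b\le b'$ satisfy $p'(u\vee u')p(u\wedge u')\ge p'(u')p(u)$. Thus $u$ is stochastically increasing in $b$ by the Holley--Preston theorem \cite{Preston}. Given $u$, the two colors are independent random-cluster models with cluster weight $2$, and each is increasing in its couplings and its wiring \cite{Grimmett}. This proves the first claim.
\end{proof}

Let $W_x:=[B(x,w-1)]$. Let $L_x^j$ be the event that an open path of color $j$ joins $x$ to a vertex at distance $w$, and let $L_x:=L_x^1\cup L_x^2$. These events depend only on $Y_{W_x}$.

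\begin{lemma}\label{lem:extreme}
We have $\varphi^+_{W_x}(L_x^1)=\varphi^-_{W_x}(L_x^2)\le\delta^2$. If $i$ is $x$ or an edge at $x$, the laws of $Y_i$ under $\varphi^+_{W_x}$ and $\varphi^-_{W_x}$ have total variation distance at most $\delta^2$.
\end{lemma}
\begin{proof}
We may assume that some vertex has distance $w$ from $x$, since otherwise both claims are trivial. Let $B:=B(x,w-1)$, and let $\mu^\beta$ be $\mu_B$ with all outside phases equal to $\beta$. The cluster representations of $\mu^0$ and $\mu^{\pi/2}$ are $\varphi^+_{W_x}$ and $\varphi^-_{W_x}$. For $z\in B(x,1)$, let $p_z$ be the $\varphi^+_{W_x}$-probability that $z$ is joined to $V\setminus B$ in color $1$. Since $u_z$ has a bounded density,
\[
\mu^0(\cos\theta_z)=\varphi^+_{W_x}\big(\sin u_z;\ z\text{ is joined to }V\setminus B\text{ in color }1\big)\ge cp_z^2 .
\]
Now contract $V\setminus B$ to a single vertex and apply \eqref{eq:LR} in the contracted graph. Together with \eqref{eq:small}, this gives $\mu^0(\cos\theta_z)\le\sum_{z'\in\partial B}\Gamma_B(z,z')\le\delta^5$. Hence $p_z\le C\delta^{5/2}$, and the first claim follows by the symmetry between the colors.

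Flipping $s^1$ on $V\setminus B$ and on all vertices joined to it in color $1$ maps $\mu^{\pi/4}$ to $\mu^{3\pi/4}$. By Lemma~\ref{lem:mono}, this changes a phase in $B(x,1)$ with probability at most $\sum_zp_z\le\delta^2$. After a rotation, the marginals of $\mu^0$ and $\mu^{\pi/2}$ on $B(x,1)$ are within $\delta^2$ in total variation. Given these phases, $Y_i$ has the same law in both cases.
\end{proof}

\section{Sparse interaction patterns}\label{sec:sparse}

\subsection{Frustrated boundary conditions}
A local resampling of $X$ has to keep the distant signs fixed. Let $D$ be a domain and let $T\subset V$ satisfy $\dist(T,V(D))\ge w$. For $X\in\cX$, the $\hmu$-conditional law of $Y_D$ given $Y_{I\setminus D}$ and $s_T$ is
\begin{equation}\label{eq:nu}
\nu_X=\varphi_D^b(\,\cdot\mid F).
\end{equation}
Here $b$ is induced by $Y_{I\setminus D}$ and by wiring $T$ in both colors, and $F$ is the event that no open path of color $j$ joins two vertices of $T$ with different signs $s^j$, for $j=1,2$. The event $F$ is preserved when bonds are closed, and it holds when all bonds in $D$ are closed. It is not monotone for our order, so Lemma~\ref{lem:mono} does not apply to $\nu_X$.

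The next proposition shows that $\nu_X$ is nevertheless insensitive to all distant data, provided the nearby fixed variables are typical. We write $|\lambda|$ for the mass of a measure $\lambda$.

\begin{prop}\label{prop:key}
Let $D$ and $T$ be as above. Let $i\in D$ be a vertex $x$ or an edge at a vertex $x$, and put $O:=[B(x,r)]\setminus D$. There are subprobability measures $\lambda_y$, depending measurably on the value $y$ of $Y_O$, such that
\[
\nu_X(Y_i\in\cdot\,)\ge\lambda_{Y_O}\quad\text{for every }X\in\cX,\qquad\text{and}\qquad\varphi\big(1-|\lambda_{Y_O}|\big)\le\delta^{1/4}.
\]
\end{prop}

The idea is to find an annulus in which the clusters of $T$ are thin compared with their volume further inside, and to cut them there. Related comparisons of surface and volume appear in Pirogov--Sinai theory \cite{Zah}.

\begin{proof}
\emph{Step 1: typical environments.} Let $z\in V(D)\cap B(x,r-w)$. Then $W_z$ contains no vertex of $T$, and $W_z\setminus D\subset O$. Let $\varphi_z^{\pm,y}$ be $\varphi^\pm_{W_z}$ conditioned to agree with $y$ on $W_z\setminus D$. If $g$ is an increasing function of $Y_{W_z}$, then $\varphi_z^{\pm,y}(g)$ is increasing in $y$. The marginal of $\varphi$ on $W_z$ lies between $\varphi^-_{W_z}$ and $\varphi^+_{W_z}$, so
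\begin{equation}\label{eq:average}
\varphi\big(\varphi_z^{+,Y_O}(g)\big)\le\varphi^+_{W_z}(g),\qquad\varphi\big(\varphi_z^{-,Y_O}(g)\big)\ge\varphi^-_{W_z}(g).
\end{equation}
Put $g_i:=u_x$ if $i=x$, and $g_i:=\omega_i^1-\omega_i^2$ otherwise. We call $y$ \emph{good} if
\begin{align}
\varphi_z^{+,y}(L_z^1)+\varphi_z^{-,y}(L_z^2)&\le\delta\quad\text{for all }z\in V(D)\cap B(x,r-w),\label{eq:good1}\\
\varphi_x^{+,y}(g_i)-\varphi_x^{-,y}(g_i)&\le\delta.\label{eq:good2}
\end{align}
By \eqref{eq:average}, Lemma~\ref{lem:extreme} and Markov's inequality, $Y_O$ is good with $\varphi$-probability at least $1-Cv(r)\delta$. If $y$ is not good, set $\lambda_y:=0$. From now on fix $X$ such that $y=Y_O$ is good. Configurations on $D$ are extended by the values of $X$ outside $D$.

\emph{Step 2: shielding.} For $k\le r-2w$ let $D_k:=D\cap[B(x,k)]$. We say that $D_k$ is \emph{shielded} if no open path without edges in $D_k$ joins $V(D_k)$ to $T$. This event does not depend on $Y_{D_k}$, and when it occurs, neither does $F$. The Markov property and Lemma~\ref{lem:mono} therefore give:
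\begin{itemize}
\item[(S)] Let $z\in V(D)$ with $W_z\subset[B(x,k)]$. On the event that $D_k$ is shielded, the $\nu_X$-conditional law of $Y_{W_z}$, given all variables outside $D\cap W_z$, lies stochastically between $\varphi_z^{-,y}$ and $\varphi_z^{+,y}$.
\end{itemize}
Let $\cC$ be the set of vertices of $V(D)$ that are joined to $T$, and put
\[
\cC_k:=\cC\cap\big(B(x,k+w+1)\setminus B(x,k)\big).
\]
To \emph{cut at $k$} means to close, in both colors, all edges of $D$ that touch $\cC_k$. We claim that $D_k$ is shielded after the cut.

Suppose instead that an open path without edges in $D_k$ still joins some $z\in V(D_k)$ to $T$. Follow it until it first reaches distance $w$ from $z$. If this segment had no edge in $D$, then $y$ alone would force $L_z$, contrary to \eqref{eq:good1}. So it contains an edge of $D\setminus D_k$. The endpoints of this edge lie in $B(x,k+w+1)\setminus B(x,k)$ and were joined to $T$ before the cut. They belong to $\cC_k$, so the edge has been closed. This contradiction proves the claim.

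\emph{Step 3: the clusters of $T$ rarely approach $x$.} Let $m_l:=|\cC\cap B(x,3wl)|$ and $l_*:=\lfloor r/(6w)\rfloor$. If $m_1\ge1$, there is $1\le l\le l_*$ with
\[
m_{l+1}-m_l\le m_l/v(2w).
\]
Indeed, otherwise $(1+1/v(2w))^{l_*}\le v(r)$, which is false because $l_*/v(2w)\ge cw$. Put $k:=3wl+w$ and $h:=\lceil m_l/v(2w)\rceil\ge1$. A greedy selection shows that the following event occurs:
\[
\cE_{l,h}:\quad|\cC_k|\le h,\text{ and }\cC\cap B(x,k-w)\text{ contains $h$ vertices at mutual distances}>2w.
\]
Each of these vertices $z$ satisfies $L_z$ by a path within $B(x,k)$, which the cut at $k$ leaves intact. So the cut maps $\cE_{l,h}\cap F$ into $\cE'_{l,h}\cap F$, where $\cE'_{l,h}$ is the event that $D_k$ is shielded and that $L_z$ holds for some $h$ vertices $z\in V(D)\cap B(x,k-w)$ at mutual distances greater than $2w$.

For such vertices the domains $W_z$ are disjoint. Applying (S) and \eqref{eq:good1} to one vertex at a time, and summing over their positions, we obtain
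\[
\nu_X(\cE'_{l,h})\le(v(r)\delta)^h .
\]
The cut does not change $u$, and it closes at most $2\Delta h$ bonds. Closing a bond multiplies the density by at least $e^{-2\kappa}$. A configuration has at most $(1+v(r))^h4^{\Delta h}$ preimages in $\cE_{l,h}$, since it suffices to specify $\cC_k$ and the bonds touching it. Hence $\nu_X(\cE_{l,h})\le(Cv(r)^2\delta)^h$. Summing over $l\le l_*$ and $h\ge1$ gives $\nu_X(m_1\ge1)\le\delta^{1/2}$.

If $m_1=0$, then $\cC_{w-1}$ is empty and the cut at $w-1$ does nothing. By Step 2,
\begin{equation}\label{eq:shield}
\nu_X(D_{w-1}\text{ is shielded})\ge1-\delta^{1/2}.
\end{equation}

\emph{Step 4: a common lower bound.} On the event in \eqref{eq:shield}, let $p$ be the conditional density of $Y_i$ given all variables outside $D_{w-1}=D\cap W_x$. Let $p^+$ be the density of $Y_i$ under $\varphi_x^{+,y}$, which depends only on $y$. If $i$ is an edge, then (S), \eqref{eq:good2} and a monotone coupling give $|p-p^+|\le\delta$.

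If $i=x$, let $\Theta$ be the difference of the two distribution functions. Then $\int|\Theta|\le\delta$ by (S) and \eqref{eq:good2}, and $\Theta'=p-p^+$ is bounded by $C$ and $C$-Lipschitz by Lemma~\ref{lem:mono}. If $|\Theta'|=a$ at some point, then $|\Theta'|\ge a/2$ on an interval of length $ca$, which forces $ca^3\le\delta$.

In both cases $|p-p^+|\le C\delta^{1/3}$. By \eqref{eq:shield} we can take for $\lambda_y$ the measure with density $(1-\delta^{1/2})(p^+-C\delta^{1/3})_+$. Its mass is at least $1-C\delta^{1/3}$, and Step 1 completes the proof.
\end{proof}

\subsection{Local erasure of the initial state}
We now arrange local resamplings so that Proposition~\ref{prop:key} is applied only where the nearby variables have already forgotten the input. Common lower bounds are used in a similar way in coupling from the past \cite{HS,Spinka}. The geometric ingredient combines the random partitions of \cite{CKR} with the Lov\'asz local lemma, as in \cite{KL}. Diameters refer to the distance in $(V,E)$.

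\begin{lemma}\label{lem:cover}
Let $\tau:=4rw$. There are partitions $\cQ_1,\dots,\cQ_w$ of $V$ into cells of diameter at most $4w\tau$ such that every ball $B(x,\tau)$ lies in a cell of at least one of them.
\end{lemma}
\begin{proof}
Independently for each $l$, give the vertices independent uniform labels. Put two vertices in the same cell of $\cQ_l$ if their balls of radius $(2l-1)\tau$ have the same vertex of least label. The ball $B(x,\tau)$ lies in one cell if the least label in $B(x,2l\tau)$ is found in $B(x,(2l-2)\tau)$. This has probability $p_l=|B(x,(2l-2)\tau)|/|B(x,2l\tau)|$. The product of the $p_l$ telescopes, so $\sum_lp_l\ge w\,v(2w\tau)^{-1/w}\ge w/2$. Thus all $w$ attempts fail at $x$ with probability at most $e^{-w/2}$. This event depends only on the labels in $B(x,2w\tau)$. Since $e\cdot e^{-w/2}v(4w\tau)\le1$, the local lemma shows that with positive probability it occurs at no vertex.
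\end{proof}

We store each bond variable at one of its endpoints, so that $X=(X_x)_{x\in V}$.

\begin{definition}
An \emph{update} with support $Q\subset V$ resamples some of the variables stored in $Q$ from their $\hmu$-conditional law given all others. This law must depend only on $X_Q$, and the new values are a measurable function of $X_Q$ and an independent seed.

A \emph{layer} is a family of updates with disjoint supports. A \emph{sweep of range $R$} is a finite sequence of layers that reads the same in both directions, with independent seeds, such that the number of layers times the largest diameter of a support is at most $R$.
\end{definition}

We store each seed at a vertex of its support. A sweep is then a map $X\mapsto\Phi(X,U)$ with independent $U=(U_z)_{z\in V}$, and $\Phi(X,U)_x$ depends only on $X$ and $U$ in $B(x,R)$. Its Markov kernel $P$ is reversible for $\hmu$, because each layer is reversible and their order is symmetric.

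\begin{prop}\label{prop:sweep}
There are a sweep of range $R:=16w^2\tau$ and events $G_x$, $x\in V$, with the following properties. The event $G_x$ depends only on $U_{B(x,R)}$ and has probability at least $1-\delta^{1/5}$. For $U\in G_x$, the map $X\mapsto\Phi(X,U)_x$ is constant on $\cX$.
\end{prop}
\begin{proof}
For a cell $Q$ from Lemma~\ref{lem:cover}, let $Q^\circ:=\{x:B(x,2r)\subset Q\}$. Put $\Lambda_l:=\bigcup_{Q\in\cQ_l}Q^\circ$ and define
\[
Z_0:=V,\qquad Z_l:=\{x:\dist(x,Z_{l-1}\setminus\Lambda_l)\le r+1\},\qquad K_l:=I\setminus[Z_l].
\]
If $x\in Z_w$, then for every $l$ some vertex outside $\Lambda_l$ lies within distance $(r+1)w\le\tau-2r$ of $x$. This contradicts Lemma~\ref{lem:cover}. Hence $K_0=\emptyset$ and $K_w=I$. Note also that $K_l\setminus[\Lambda_l]\subset K_{l-1}$.

\emph{The first $w$ layers.} In layer $l$, for each $Q\in\cQ_l$, put $T:=\{z:\dist(z,Q^\circ)>w\}$ and resample $Y_{[Q^\circ]}$ together with $s_{V\setminus T}$. The conditional law involves only variables within distance $w+1$ of $Q^\circ$. We implement the update as follows. First the $Y_i$ with $i\in[Q^\circ]\cap K_l$ are drawn one at a time, vertices before edges; we call these steps \emph{draws}. Then the remaining variables are sampled from their conditional law.

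At the draw of $i$, the indices of $[Q^\circ]$ that are not yet drawn form a domain $D\ni i$, with $\dist(T,V(D))\ge w$. The required law of $Y_i$ is therefore the marginal of \eqref{eq:nu}. Let $x\in Q^\circ$ be $i$ or an endpoint of $i$, and take $O$ and $\lambda$ from Proposition~\ref{prop:key}. Use two fresh uniform variables $\xi,\xi'$. If $\xi<|\lambda_{Y_O}|$, the draw \emph{succeeds}, and $Y_i$ is sampled from the normalization of $\lambda_{Y_O}$ as a function of $(Y_O,\xi')$ only. Otherwise it is sampled from the normalized remainder. This defines an update with support $Q$.

Since $x\notin Z_l$ and $B(x,r+1)\subset Q$, the set $B(x,r+1)\setminus Q^\circ$ does not meet $Z_{l-1}$. Thus every index of $O$ either was drawn earlier in the same update or belongs to $K_{l-1}\setminus[\Lambda_l]$. By induction on $l$, all values on $K_l$ after layer $l$ come from draws. So do all values in the environment $Y_O$ of a draw. We call the draws that produced them its \emph{parents}; this relation is deterministic.

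Call a draw \emph{clean} if it and all its ancestors succeed. By induction along the draws, the seeds alone decide whether a draw is clean and, if so, what its value is. We may therefore compute the probability of being clean with an input of law $\hmu$. For this input each $Y_O$ is distributed according to $\varphi$, so each draw fails with probability at most $\delta^{1/4}$. The ancestors of a draw lie within distance $R/4$, so their number is at most $w^C$.

Let $G'_x$ be the event that, after layer $w$, all values on $W_x$ come from clean draws and do not satisfy $L_x$. It depends only on the seeds in $B(x,R/4+w)$. Lemmas~\ref{lem:mono} and~\ref{lem:extreme} give $\varphi(L_x)\le2\delta^2$, and hence $\PP(G'_x)\ge1-w^C\delta^{1/4}$.

\emph{The next $w$ layers.} In layer $w+l$, for each $Q\in\cQ_l$, resample only $s_{Q^\circ}$. The seed consists of a fair sign for each vertex of $Q^\circ$ and each color. Every cluster contained in $Q^\circ$ takes the sign provided at its first vertex, in a fixed order of $V$. All other clusters keep their signs.

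On $G'_x$, the two clusters of $x$ are determined by the seeds and lie in $B(x,w-1)$. By Lemma~\ref{lem:cover} they are contained in some $Q^\circ$. Their final signs are those of their last resampling. So on $G'_x$, the value of $X_x$ after layer $2w$ does not depend on the input.

Finally, append the same $2w$ layers in reverse order, with new seeds. This gives a sweep of range $R$, and the events $G_x:=\bigcap_{z\in B(x,R/2)}G'_z$ have the stated properties.
\end{proof}

\subsection{Global stability}

\begin{theorem}\label{thm:main}
Consider \eqref{eq:sde} on a finite network that satisfies \eqref{eq:growth}. There is $C=C(\gamma,\kappa)$ such that
\begin{equation}\label{eq:main}
\exp(-C\chi^C)\le\alpha\le\frac2\chi .
\end{equation}
For every initial law $\rho_0$,
\begin{equation}\label{eq:decay}
H(\rho_t|\mu)\le e^{-\alpha t}H(\rho_0|\mu)\quad(t\ge0),\qquad\frac1NH(\rho_t|\mu)\le Ce^{-\alpha t}\quad(t\ge1).
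\end{equation}
\end{theorem}

We iterate the sweep and apply subadditivity of entropy to the seeds. The influence of a seed spreads along a subcritical space-time cluster, as in information percolation \cite{LS}; see \cite{CGT} for concentration bounds from similar codings. For a log-Sobolev inequality this cluster must be small even \emph{conditionally on the final configuration}. We obtain this by reversing time.

\begin{proof}
Take the sweep of Proposition~\ref{prop:sweep}, and put $\eps:=\delta^{1/5}$ and $M:=v(7R)$. As $M\le w^C$, we have
\begin{equation}\label{eq:eps}
4eM^2(2M\eps)^{1/2}\le\tfrac12 .
\end{equation}
Let $X^0$ have law $\hmu$, and let $X^k:=\Phi(X^{k-1},U^k)$ for $1\le k\le n$, with independent seeds. Call the point $(x,k)$ \emph{bad} if $U^k\notin G_x$.

\emph{Step 1: bad points given the final state.} Let $S\subset V\times\{1,\dots,n-1\}$, and suppose that points of $S$ with equal times have distance greater than $6R$. We claim that almost surely
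\begin{equation}\label{eq:peierls}
\PP(\text{all points of $S$ are bad}\mid X^n)\le(2M\eps)^{|S|/2}.
\end{equation}

Consider one update with support $Q$ in the stationary chain. Given the variables it keeps, the joint law of the old values, the seed and the new values depends only on the kept variables in $Q$. Hence the conditional law of the old values and the seed, given the new configuration, depends only on that configuration in $Q$. Conditioning on later seeds does not change this law.

We may thus generate the whole process backwards, one update at a time. Start from $X^n\sim\hmu$ and set
\[
(X^{k-1},U^k)=\Phi^*(X^k,\tilde U^k),
\]
where the $\tilde U_z^k$ are new independent seeds, and the output of $\Phi^*$ at $x$ depends only on its arguments in $B(x,R)$.

For $k<n$, the event that $(x,k)$ is bad depends on $X^k$ and $\tilde U^k$ in $B(x,2R)$, and its probability is at most $\eps$. By reversibility, the law of $X^k$ given $X^{k+1}$ is $P(X^{k+1},\cdot)$. By Proposition~\ref{prop:sweep}, its marginal on $B(x,2R)$ is within $v(2R)\eps$ in total variation of that of $\hmu P=\hmu$. Therefore
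\[
\PP((x,k)\text{ is bad}\mid X^{k+1})\le\eps+v(2R)\eps\le2M\eps .
\]
Given $X^n,\tilde U^n,\dots,\tilde U^{k+2}$, which determine $X^{k+1}$ and all bad points at times at least $k+2$, this event depends only on $\tilde U^k$ and $\tilde U^{k+1}$ in $B(x,3R)$. Such events are thus conditionally independent for vertices at distance greater than $6R$. At least half of the points of $S$ have times of the same parity. Conditioning successively along these times proves \eqref{eq:peierls}.

\emph{Step 2: the influence of one seed.} Fix $(z,k)$ with $1\le k\le n$, and define
\[
\cA_k:=B(z,R),\qquad\cA_m:=\{x:(x,m)\text{ is bad},\ \dist(x,\cA_{m-1})\le R\},\quad m>k.
\]
These sets do not depend on $U_z^k$, and a change of $U_z^k$ can change $X^m$ only on $\cA_m$.

For $k<m<n$, choose by a fixed rule a maximal subset $S_m\subset\cA_m$ with mutual distances greater than $6R$. Let
\[
S:=\{(z,k)\}\cup\bigcup_{k<m<n}(S_m\times\{m\}),\qquad\Lambda(S):=\bigcup_{(x,m)\in S,\ m\ge n-1}B(x,7R),
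\]
and $\sigma:=|S|-1$. With $S_k:=\{z\}$, every vertex of $\cA_{m+1}$ lies within distance $7R$ of $S_m$. This has three consequences.
\begin{enumerate}[label=(\roman*)]
\item We have $\cA_n\subset\Lambda(S)$ and $|\Lambda(S)|\le(\sigma+1)M$.
\item The set $S$ is connected in the graph that links points at consecutive times and at distance at most $7R$. This graph has degrees at most $2M$. A walk around a spanning tree shows that, given $(z,k)$ and $\sigma$, there are at most $(2M)^{2\sigma}$ possible sets $S$.
\item If $y\in\Lambda(S)$, then $n-k\le\sigma+1$ and $\dist(y,z)\le7R(\sigma+1)$. Given $y$ and $\sigma$, this leaves at most $M(\sigma+2)^{\gamma+1}$ choices of $(z,k)$.
\end{enumerate}

\emph{Step 3: the entropy estimate.} Let $f>0$ be a smooth function of the phases, regarded as a function on $\cX$. Write $\Ent_{z,k}$ for the entropy in the variable $U_z^k$. Conditioning on $X^0$ and using subadditivity, we get
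\begin{equation}\label{eq:subadd}
\Ent_\mu f\le\Ent_{\hmu}(P^nf)+\sum_{z,k}\EE\big[\Ent_{z,k}f(X^n)\big].
\end{equation}
The value of $X^n$ is the same for all $X^0$ unless there are bad points $(x_m,m)$, $1\le m\le n$, with $\dist(x_m,x_{m+1})\le R$. This has probability at most $N(M\eps)^n$. So the oscillation of $P^nf$ tends to zero, and the first term in \eqref{eq:subadd} vanishes as $n\to\infty$.

By Step 2, the random variable $(\mu_{\Lambda(S)}f)(X^n)$ does not depend on $U_z^k$. We insert it into \eqref{eq:var}, sum over the possible values $S'$ of $S$, and apply \eqref{eq:peierls} to $S'\setminus\{(z,k)\}$. This gives
\begin{align*}
\EE\big[\Ent_{z,k}f(X^n)\big]&\le\sum_{S'}\EE\Big[\PP(S=S'\mid X^n)\,\Psi\big(f,\mu_{\Lambda(S')}f\big)(X^n)\Big]\\
&\le\sum_{S'}(2M\eps)^{(|S'|-1)/2}\,\mu\big(\Ent_{\mu_{\Lambda(S')}}f\big).
\end{align*}
Terms with $\Lambda(S')=\emptyset$ vanish. We apply Lemma~\ref{lem:localLSI} with $\eta=1/M$ and use (i)--(iii). The sum in \eqref{eq:subadd} is then at most
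\[
e^{CM^{2\gamma}}\sum_{\sigma\ge0}M(\sigma+2)^{\gamma+1}(2M)^{2\sigma}(2M\eps)^{\sigma/2}e^{\sigma+1}\sum_{y\in V}\cI_y(f),
\]
uniformly in $n$. By \eqref{eq:eps} the series in $\sigma$ is at most $CM$. Since $M\le C\chi^C$, this proves the lower bound in \eqref{eq:main}.

\emph{Step 4: the remaining claims.} Linearizing the log-Sobolev inequality gives $\frac\alpha2\Var_\mu g\le\mu(|\nabla g|^2)$. Let $\zeta$ be a unit eigenvector of $\Gamma$ with eigenvalue $\chi$. The functions $\sum_x\zeta_x\cos\theta_x$ and $\sum_x\zeta_x\sin\theta_x$ have mean zero. Their variances add up to $\chi$, and their squared gradients add up to $1$. Hence $\alpha\le2/\chi$.

The first bound in \eqref{eq:decay} was noted in Section~\ref{sec:tools}. For a deterministic initial state, Girsanov's theorem bounds the entropy of $\rho_1$ relative to the heat kernel at time one by $N(\kappa\Delta)^2/4$. That kernel has density at most $e^{CN}$ with respect to $\mu$. Thus $H(\rho_1|\mu)\le CN$, and by convexity this holds for every $\rho_0$. As $\alpha\le2$, the second bound follows.
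\end{proof}

\begin{corollary}\label{cor:local}
Let $g$ depend only on the phases in $B(x,\ell)$. Suppose that $|g|\le1$ and that $g$ is $1$-Lipschitz for the maximum distance. There are $C',c'>0$, depending only on $\gamma,\kappa,\ell$ and an upper bound for $\chi$, such that for all configurations $\theta$, all $t\ge0$ and all $\Lambda\subset V$,
\begin{align}
|\EE_\theta g(\theta(t))-\mu(g)|&\le C'e^{-c't},\label{eq:local}\\
|(\mu_\Lambda g)(\theta)-\mu(g)|&\le C'e^{-c'\dist(x,V\setminus\Lambda)}.\label{eq:wsm}
\end{align}
\end{corollary}
\begin{proof}
Let $t\ge1$, $m:=\lceil(1+15\kappa\Delta)t\rceil$ and $B:=B(x,\ell+m)$. The network induced on $B$ satisfies \eqref{eq:growth}, and by Ginibre's inequality its susceptibility is at most $\chi$. Let $\mu^{(B)}$ be its invariant measure.

Run both systems with the same initial phases and Brownian motions. Let $\epsilon_j(t)$ be the largest difference of the lifted phases on $B(x,\ell+m-j)$. Then $\epsilon_0(t)\le2\kappa\Delta t$ and $\epsilon_{j+1}(t)\le2\kappa\Delta\int_0^t\epsilon_j$, so $\epsilon_m(t)\le(2\kappa\Delta t)^{m+1}/(m+1)!\le e^{-t}$. Theorem~\ref{thm:main} on $B$ and Pinsker's inequality yield
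\begin{equation}\label{eq:compare}
|\EE_\theta g(\theta(t))-\mu^{(B)}(g)|\le e^{-t}+C\,v(\ell+m)^{1/2}\exp\big(-\tfrac t2e^{-C\chi^C}\big).
\end{equation}
Integration against $\mu$ gives the same bound for $|\mu(g)-\mu^{(B)}(g)|$, and \eqref{eq:local} follows.

If $B\subset\Lambda$, then \eqref{eq:compare} also holds for the dynamics with the phases outside $\Lambda$ frozen, which preserves $\mu_\Lambda$. Integrating against $\mu_\Lambda$ and choosing $t$ proportional to $\dist(x,V\setminus\Lambda)$ gives \eqref{eq:wsm}.
\end{proof}

\begin{remark}
Each phase is uniform under $\mu$. By \eqref{eq:local}, the law of every single oscillator therefore converges exponentially fast to the splay state, uniformly in $N$ and in the initial state. This is the counterpart for \eqref{eq:sde} of the convergence studied in \cite{KW}.
\end{remark}

\subsection{Limitations of the approach}
\begin{enumerate}[label=(\roman*)]
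\item Polynomial growth enters Lemma~\ref{lem:localLSI}, the cut in Proposition~\ref{prop:key}, and Lemma~\ref{lem:cover}. We do not know whether bounded susceptibility suffices on expanders or power law graphs.
\item The bounds \eqref{eq:main} identify the threshold exactly, but not the order at which $\alpha$ vanishes there.
\item The cluster representation uses the attractive cosine interaction.
\item We assume identical oscillators. If intrinsic frequencies $\varpi_x$ with mean $\bar\varpi$ are added to \eqref{eq:sde}, the derivative of the entropy gains the term $\sum_x(\varpi_x-\bar\varpi)\mu(\partial_{\theta_x}f_t)$, by rotation invariance of $\mu$. Since $|\mu(\partial_{\theta_x}f_t)|^2\le\cI_x(f_t)$, Young's inequality gives
\[
H(\rho_t|\mu)\le e^{-\alpha t/2}H(\rho_0|\mu)+\frac1\alpha\sum_x(\varpi_x-\bar\varpi)^2 .
\]
This controls the entropy per node by the variance of the frequencies. It does not prove convergence to the perturbed steady state at a uniform rate.
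\end{enumerate}

\section{Graph examples}\label{sec:examples}

\subsection{Lattices}
Let $d\ge2$ and let $A$ be the nearest-neighbor adjacency matrix. Subgraphs of $\Z^d$ and discrete tori satisfy \eqref{eq:growth} with $\gamma=2d$. Let $\Gamma_\infty$ be the increasing limit of $\Gamma_{Q_\ell}$, where $Q_\ell:=\{-\ell,\dots,\ell\}^d$. The \emph{critical coupling} is
\[
\kappa_c:=\sup\Big\{\kappa:\sum_{y\in\Z^d}\Gamma_\infty(0,y)<\infty\Big\}.
\]
It is finite by \cite{FS} and Ginibre's inequality. For $d=2$ it is the Berezinskii--Kosterlitz--Thouless point, which separates exponential from power law decay \cite{EL}.

\begin{prop}\label{prop:lattice}
If $\kappa<\kappa_c$, then $\alpha$ is bounded away from zero, uniformly over all finite subgraphs of $\Z^d$ and all tori $(\Z/n\Z)^d$. The system \eqref{eq:sde} on $\Z^d$ then has a unique invariant measure. This measure is the only Gibbs measure, and it satisfies \eqref{eq:local} and, for finite $\Lambda$, \eqref{eq:wsm}.

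If $\kappa\ge\kappa_c$, then $\alpha\to0$ along boxes and along tori of diverging side length.
\end{prop}
\begin{proof}
We recall the finite-size criterion of \cite{Lieb}. If $\Gamma_\infty(0,\cdot)$ is summable, then $\sum_{z\in\partial Q_\ell}\Gamma_{Q_\ell}(0,z)<1$ for some $\ell$. Conversely, under this condition iteration of \eqref{eq:LR} gives exponential decay on $\Z^d$ and, uniformly, on all tori with $n>2\ell+2$. The condition is open in $\kappa$, so $\Gamma_\infty(0,\cdot)$ is summable exactly when $\kappa<\kappa_c$.

Let $\kappa<\kappa_c$. Since $\chi$ is at most the largest row sum of $\Gamma$, it is bounded on all the networks in question, and Theorem~\ref{thm:main} applies. The proof of \eqref{eq:compare} applies the theorem only on $B$, so it remains valid on $\Z^d$. The infinite system is a Feller process on a compact space and thus has an invariant measure. Integrating \eqref{eq:compare} against it gives \eqref{eq:local} and \eqref{eq:wsm} as before. These imply uniqueness of the invariant measure and of the Gibbs measure, and that the two coincide.

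Let $\kappa\ge\kappa_c$. We have $\chi\ge N^{-1}\sum_{x,y}\Gamma(x,y)$. By Ginibre's inequality, the lower limit of this quantity along boxes or tori is at least $\sum_{y\in Q_\ell}\Gamma_{Q_\ell}(0,y)$ for every $\ell$. Hence $\chi\to\infty$, and $\alpha\le2/\chi\to0$.
\end{proof}

\subsection{Heterogeneous networks}
By Ginibre's inequality, the bound on $\alpha$ for $\kappa<\kappa_c$ persists if the lattice edges carry arbitrary weights in $[0,1]$. It therefore holds for every realization of a diluted or randomly weighted lattice.

On a general network, the inequality $\Gamma(x,y)\le1_{\{x=y\}}+\frac12\sum_zJ_{xz}\Gamma(z,y)$ of Aizenman and Simon \cite{ASa}, applied to a nonnegative top eigenvector of $\Gamma$, gives
\[
\chi\le\big(1-\tfrac12\kappa\,n(A)\big)^{-1}\qquad\text{if }\kappa\,n(A)<2.
\]
Under \eqref{eq:growth}, Theorem~\ref{thm:main} thus contains the whole range predicted by mean-field theory. The true range can be much larger. On nearest-neighbor rings, \eqref{eq:LR} and the exponential decay along paths show that $\chi$ is bounded in $N$ for every $\kappa$. Global stability then holds at all couplings, although the mean-field threshold is $\kappa=1$.

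\subsection*{Conclusion}
On networks of polynomial growth, identical noisy Kuramoto oscillators relax at a rate independent of the network size exactly when their equilibrium susceptibility is bounded. In particular, on $\Z^d$ the dynamical threshold equals the equilibrium one. Networks of exponential growth and convergence in the presence of distributed frequencies remain open.

\begin{thebibliography}{99}\small
\bibitem{ASa} M.~Aizenman and B.~Simon. Local Ward identities and the decay of correlations in ferromagnets. \emph{Comm. Math. Phys.} 77, 1980.
\bibitem{ASb} M.~Aizenman and B.~Simon. A comparison of plane rotor and Ising models. \emph{Phys. Lett. A} 76, 1980.
\bibitem{AKV} N.~Anari, F.~Koehler and T.-D.~Vuong. Trickle-down in localization schemes and applications. \emph{STOC}, 2024.
\bibitem{BGL} D.~Bakry, I.~Gentil and M.~Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.
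\bibitem{BB} R.~Bauerschmidt and T.~Bodineau. A very simple proof of the LSI for high temperature spin systems. \emph{J. Funct. Anal.} 276, 2019.
\bibitem{BBD} R.~Bauerschmidt, T.~Bodineau and B.~Dagallier. A criterion on the free energy for log-Sobolev inequalities in mean-field particle systems. arXiv:2503.24372.
\bibitem{BD} R.~Bauerschmidt and B.~Dagallier. Log-Sobolev inequality for near critical Ising models. \emph{Comm. Pure Appl. Math.} 77, 2024.
\bibitem{BFL} J.~Bricmont, J.-R.~Fontaine and L.~J.~Landau. On the uniqueness of the equilibrium state for plane rotators. \emph{Comm. Math. Phys.} 56, 1977.
\bibitem{CKR} G.~Calinescu, H.~Karloff and Y.~Rabani. Approximation algorithms for the 0-extension problem. \emph{SIAM J. Comput.} 34, 2005.
\bibitem{Chayes} L.~Chayes. Discontinuity of the spin-wave stiffness for the two-dimensional XY model. \emph{Comm. Math. Phys.} 197, 1998.
\bibitem{CGT} J.-R.~Chazottes, S.~Gallo and D.~Takahashi. Finitary coding and Gaussian concentration for random fields. arXiv:2602.14618.
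\bibitem{DL} L.~D'Alimonte and P.~Lammers. Free energy analyticity of the disordered XY model and Debye screening in the 2D Coulomb gas. arXiv:2603.28734.
\bibitem{DSS} J.~Ding, J.~Song and R.~Sun. A new correlation inequality for Ising models with external fields. \emph{Probab. Theory Related Fields} 186, 2023.
\bibitem{DF} J.~Dub\'edat and H.~Falconet. Random clusters in the Villain and XY models. arXiv:2210.03620.
\bibitem{EL} D.~van Engelenburg and M.~Lis. An elementary proof of phase transition in the planar XY model. arXiv:2110.09465.
\bibitem{FS} J.~Fr\"ohlich and T.~Spencer. The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. \emph{Comm. Math. Phys.} 81, 1981.
\bibitem{Ginibre} J.~Ginibre. General formulation of Griffiths' inequalities. \emph{Comm. Math. Phys.} 16, 1970.
\bibitem{Grimmett} G.~Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.
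\bibitem{HS} O.~H\"aggstr\"om and J.~E.~Steif. Propp--Wilson algorithms and finitary codings for high noise Markov random fields. \emph{Combin. Probab. Comput.} 9, 2000.
\bibitem{KL} R.~Krauthgamer and J.~R.~Lee. The intrinsic dimensionality of graphs. \emph{Combinatorica} 27, 2007.
\bibitem{KW} C.~Kuehn and T.~W\"ohrer. Global stability for McKean--Vlasov equations on large networks. arXiv preprint, December 2023.
\bibitem{LRW} D.~Lacker, K.~Ramanan and R.~Wu. Local weak convergence for sparse networks of interacting processes. \emph{Ann. Appl. Probab.} 33, 2023.
\bibitem{LL} J.~Leake and A.~Li. Beyond the Bochner method: optimal spectral gaps for block dynamics of spin systems like the $O(N)$ model. arXiv:2611.05228.
\bibitem{Lieb} E.~H.~Lieb. A refinement of Simon's correlation inequality. \emph{Comm. Math. Phys.} 77, 1980.
\bibitem{LS} E.~Lubetzky and A.~Sly. Information percolation and cutoff for the stochastic Ising model. \emph{J. Amer. Math. Soc.} 29, 2016.
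\bibitem{MMP} A.~Messager, S.~Miracle-Sol\'e and C.-E.~Pfister. Correlation inequalities and uniqueness of the equilibrium state for the plane rotator ferromagnetic model. \emph{Comm. Math. Phys.} 58, 1978.
\bibitem{Preston} C.~J.~Preston. A generalization of the FKG inequalities. \emph{Comm. Math. Phys.} 36, 1974.
\bibitem{Riv} V.~Rivasseau. Lieb's correlation inequality for plane rotors. \emph{Comm. Math. Phys.} 77, 1980.
\bibitem{Spinka} Y.~Spinka. Finitary codings for spatial mixing Markov random fields. \emph{Ann. Probab.} 48, 2020.
\bibitem{SZ} D.~W.~Stroock and B.~Zegarli\'nski. The logarithmic Sobolev inequality for continuous spin systems on a lattice. \emph{J. Funct. Anal.} 104, 1992.
\bibitem{Zah} M.~Zahradn\'ik. An alternate version of Pirogov--Sinai theory. \emph{Comm. Math. Phys.} 93, 1984.
\end{thebibliography}

\end{document}
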